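\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\mcA}{\mathcal A}
\newcommand{\mcC}{\mathcal C}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title[Infinitely many monotone tori]{Infinitely many monotone Lagrangian tori in Fano manifolds with a Gorenstein toric degeneration}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct a 1-parameter family of valuations on any Gorenstein toric Fano variety of dimension $n\geq 2$ by perturbing its toric anticanonical section with monomials. The family crosses infinitely many walls and yields infinitely many different normal toric degenerations. Consequently, every Fano manifold of dimension $n\geq 2$ that degenerates to such a variety contains infinitely many monotone Lagrangian tori, no two of which are related by a symplectomorphism. This applies in particular to every closed monotone symplectic toric manifold of real dimension at least four and to every smooth Fano hypersurface of dimension at least two.
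\end{abstract}

\maketitle

\section{{\bf Introduction}}

Lagrangian tori connect several parts of geometry and mechanics. They are the regular fibres of integrable systems, they serve as test objects for symplectic rigidity, and in mirror symmetry they provide the coordinate charts of the mirror. The monotone ones play a distinguished role, and a basic problem is to decide how many of them a given symplectic manifold contains. A monotone toric manifold has an obvious one, the central fibre of its momentum map.

In this paper, we will show that in real dimension at least four there are always infinitely many more, and that this remains true for a large class of Fano manifolds that are not toric.

We first fix the terminology. A Fano manifold $X$ carries a K\"ahler form $\omega$ in the class $c_1(X)$, which is unique up to symplectomorphism. A Lagrangian torus $L\subset X$ is \emph{monotone} if the area of every disc with boundary on $L$ is half its Maslov index. Two tori are \emph{equivalent} if a symplectomorphism of $X$ maps one to the other.

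The first exotic monotone torus is due to Chekanov \cite{Ch}. Vianna \cite{V1} found infinitely many in $\CP^2$, and the work of Vianna \cite{V2} and Pascaleff $\&$ Tonkonog \cite{PT} extends this to all del Pezzo surfaces; see Schmitz \cite{Sch} for a recent treatment by nodal slides. In higher dimensions, infinite families were obtained for particular manifolds. Auroux \cite{Au} treated $\R^6$, Chanda $\&$ Hicks $\&$ Woodward \cite{CHW} and Diogo $\&$ Tonkonog $\&$ Vianna $\&$ Wu \cite{DTVW} lifted Vianna's tori to $\CP^n$, and Cho $\&$ Kim $\&$ Kim $\&$ Park \cite{CKKP} used cluster algebras to treat flag manifolds. Further exotic tori are constructed by Brendel \cite{Br} and, in the quadric threefold, by Brendel $\&$ Piccirilli \cite{BP}.

These infinite families rely on a four-dimensional model or on a cluster structure that is known in advance. For a general toric Fano manifold, the mutations of \cite{PT} produce a finite number of tori. To our knowledge, it has been open whether each of these manifolds contains infinitely many.

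Our construction resembles the method of De Meulenaere $\&$ Hohloch \cite{DH}, which builds on Le Floch $\&$ Palmer \cite{LP}. They keep one circle action of a toric system and perturb the other integral by the real part of an invariant monomial. The reduced spaces are spheres, and the perturbation tilts the height function on them, so that its poles move away from the toric ones.

We work in complex geometry. In this analogy, the reduced sphere becomes $\CP^1$, the height function becomes the order of vanishing at a pole, and the family of integrable systems becomes a family of valuations. At certain parameter values, the \emph{walls}, the reduced spheres are tilted. We prove that every wall can be crossed and that, for a suitable perturbation, there is no last wall. This gives

\begin{theorem}\label{introDeg}
Let $X_P$ be the Gorenstein toric Fano variety of a reflexive polytope $P$ of dimension $n\geq 2$. Then $X_P$ degenerates to infinitely many normal toric Fano varieties whose anticanonical polytopes are pairwise inequivalent under $\GL_n(\Z)$.
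\end{theorem}

A more precise version is Theorem \ref{mainTheorem}. For $\CP^2$, such degenerations were classified by Hacking $\&$ Prokhorov \cite{HP}. The symplectic consequence is

\begin{theorem}\label{introTori}
Let $X$ be a Fano manifold of dimension $n\geq2$. Assume that $X$ and a Gorenstein toric Fano variety are fibres of a flat projective family over a smooth connected curve. Then $(X,\omega)$ contains infinitely many pairwise inequivalent monotone Lagrangian tori.
\end{theorem}

\begin{corollary}\label{introCor}
The conclusion of Theorem \ref{introTori} holds for the following manifolds, provided their real dimension is at least four:
\begin{enumerate}
\item all closed monotone symplectic toric manifolds;
\item all smooth Fano hypersurfaces in projective space;
\item all manifolds of partial flags in $\C^k$.
\end{enumerate}
\end{corollary}

The proofs are distributed as follows:
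\begin{itemize}
\item In Section \ref{secSection}, we choose the perturbation.
\item In Section \ref{secFamily}, we define the family of valuations and perform the first tilt.
\item In Section \ref{secWall}, we show that every wall can be crossed.
\item In Section \ref{secNumber}, we study the far end of the family and bound the polytopes that occur.
\item In Section \ref{secTori}, we obtain a torus from each degeneration and count some of its holomorphic discs.
\item In Section \ref{secProofs}, we assemble these steps.
\end{itemize}

Several ingredients have predecessors. The piecewise linear maps that occur at a wall are of the kind studied by Akhtar $\&$ Coates $\&$ Galkin $\&$ Kasprzyk \cite{ACGK}, Ilten \cite{Il}, and Escobar $\&$ Harada \cite{EH}. For $\CP^2$, our valuations belong to the family attached to a nodal cubic in Liu $\&$ Xu $\&$ Zhuang \cite{LXZ}. The passage from degenerations to tori and discs is due to Nishinou $\&$ Nohara $\&$ Ueda \cite{NNU}, Harada $\&$ Kaveh \cite{HK}, and Galkin $\&$ Mikhalkin \cite{GM}; we include a proof of the version we need.

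The argument shows that there are infinitely many walls without computing them, and this is why no cluster structure is required. It does not apply to Fano manifolds without a Gorenstein toric degeneration.

\section{{\bf Definitions, known facts, and conventions}}

\subsection{Anticanonical polytopes}

Let $M=\Z^n$, let $N$ be the dual lattice, and write $\chi^u\in\C[M]$ for the character of $u\in M$. A polytope
$$P=\{u\in M_\R \mid \langle v_i,u\rangle\geq-1 \mbox{ for all } i\}$$
is \emph{anticanonical} if the $v_i\in N$ are primitive and each inequality defines a facet $F_i$. It is \emph{reflexive} if, in addition, its vertices lie in $M$. Two such polytopes are \emph{equivalent} if they differ by an element of $\GL_n(\Z)$. The normal toric Fano variety $X_P$ is Gorenstein precisely when $P$ is reflexive. Its anticanonical ring has the graded pieces
$$R_m=\operatorname{span}\{\chi^u \mid u\in mP\cap M\}.$$
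Let $\mcC(P)\subset\R\times M_\R$ be the cone over $\{1\}\times P$. We call the first coordinate $m$ the \emph{degree}. For lattice points we have
\begin{equation}\label{interior}
(m,u)\in\operatorname{int}\mcC(P)\quad\Leftrightarrow\quad (m-1,u)\in\mcC(P).
\end{equation}

A \emph{shear} is a degree preserving homeomorphism of $\R^{n+1}$ that agrees with an element of $\GL_{n+1}(\Z)$ on each cone of a finite rational polyhedral subdivision. Shears permute the lattice points, and compositions of shears are shears.

\begin{lemma}\label{shearLemma}
Let $P$ be anticanonical and let $T$ be a shear such that $\mcC=T(\mcC(P))$ is convex. Then $\mcC$ is the cone over $T(1,0)+P'$ for an anticanonical polytope $P'$.
\end{lemma}

\begin{proof}
Change coordinates so that $\gamma:=T(1,0)=(1,0)$. The cone $\mcC$ is rational polyhedral and has $\gamma$ in its interior. Let $\Gamma$ be its set of lattice points. By \eqref{interior}, $\mcC$ has as many interior lattice points of degree $m$ as it has lattice points of degree $m-1$. Hence its interior lattice points are exactly those of $\gamma+\Gamma$.

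Let $\ell$ be the primitive integral functional defining a facet of $\mcC$. Some interior lattice point has $\ell=1$, so $\ell(\gamma)=1$, i.e., $\ell(m,u)=m+\langle v,u\rangle$ with $v\in N$. The vector $v$ is primitive if and only if $\ker\ell$ contains a lattice vector of degree one. The facets of $\mcC(P)$ have this property. It passes to $\mcC$, because an open part of each facet of $\mcC$ is the image of an open part of a facet of $\mcC(P)$ under a degree preserving lattice automorphism.
\end{proof}

\subsection{Valuations and degenerations}

We only use valuations $v:\C[M]\setminus\{0\}\to\Z^n$ of the following kind: $\C[M]$ is embedded in a ring of formal series with exponents in $\Z^n$, and $v(f)$ is the least exponent of $f$ for a total order compatible with addition. The \emph{value semigroup} is
$$\Gamma(v):=\{(m,v(f)) \mid m\geq 0,\ 0\neq f\in R_m\}.$$
By Gaussian elimination, $R_m$ has a basis with distinct values, and
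\begin{equation}\label{count}
\Gamma(v) \mbox{ has exactly } \dim R_m \mbox{ elements of degree } m.
\end{equation}

\begin{proposition}[Anderson \cite{An}, Kaveh $\&$ Manon \cite{KM}]\label{anderson}
Suppose that $\Gamma(v)$ is the set of lattice points of the cone over a lattice translate of a rational polytope $P'$. For sufficiently divisible $r$, embed $X_P$ in $\CP^d$ by $R_r$ and embed $X_{P'}$ in $\CP^d$ by the lattice points of $rP'$. Then, in the Hilbert scheme, $X_{P'}$ lies in the closure of the $\mathrm{PGL}_{d+1}$-orbit of $X_P$.
\end{proposition}

This is the sense in which $X_P$ \emph{degenerates} to $X_{P'}$ in Theorem \ref{introDeg}.

\subsection{Counting discs}\label{subCount}

Let $L\subset X$ be a monotone torus and $0\neq u\in H_1(L;\Z)$. Fix a compatible almost complex structure and a point of $L$. Consider the holomorphic discs of Maslov index two whose boundary has class $u$ and passes through this point. If they are all regular for this constrained problem, their number modulo two is denoted by $n_L(u)$. It does not depend on the choices, so it is preserved by symplectomorphisms, and it vanishes for all but finitely many $u$. See Eliashberg $\&$ Polterovich \cite{EP} and Biran $\&$ Cornea \cite{BC}.

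\section{{\bf The perturbed section constructed from the polytope}}\label{secSection}

From now on, $P$ is reflexive and $n\geq2$. The section $1\in R_1$ vanishes on the toric boundary. We will perturb it by the characters of some vertices of $P$.

\subsection{The choice of vertices}

\begin{lemma}\label{jam}
There is a set $V$ of vertices of $P$, contained in an open linear halfspace, such that no $e\in M_\R$ satisfies $\langle v_i,e\rangle>0$ for all facets $F_i$ that meet $V$.
\end{lemma}

\begin{proof}
Choose a linear function $h$ that vanishes at no vertex, and let $V_\pm$ be the set of vertices with $\pm h>0$. Assume that both sets fail, with vectors $e_\pm$.

The ray through $e_+$ leaves $P$ through a facet $F_i$ with $\langle v_i,e_+\rangle<0$. This facet does not meet $V_+$, so $h(e_+)<0$. In the same way, $h(e_-)>0$. Thus some positive combination $e$ of $e_+$ and $e_-$ lies in $\ker h$.

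Every facet that meets $\ker h$ has vertices in both $V_+$ and $V_-$, so it satisfies $\langle v_i,e\rangle>0$. Such facets exist since $n\geq2$, hence $e\neq0$. But the ray through $e$ leaves $P$ through one of these facets, which requires $\langle v_i,e\rangle<0$. This is a contradiction.
\end{proof}

Fix such a set $V$. It is nonempty, and it is not a single vertex $p$, since $e=-p$ would violate the lemma. So $V$ spans at least a plane. By Bertini's theorem,
$$\sigma:=1+\sum_{p\in V}c_p\chi^p\ \in R_1$$
is irreducible in $\C[M]$ for generic nonzero coefficients $c_p$. We fix such coefficients.

\subsection{Coordinates adapted to $\sigma$}

Let $w\in V$ span an extremal ray of the pointed cone generated by $V$. As a vertex of a reflexive polytope, $w$ is primitive. Write $M=\Z w\oplus M'$ with projection $\pr:M\to M'$, and set $x:=\chi^w$ and $y^a:=\chi^a$ for $a\in M'$. After rescaling $x$, we have
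$$\sigma=1+x+g(x,y),$$
where $g$ collects the terms with $p\neq w$. Since the ray of $w$ is extremal, there is an injective homomorphism $\lambda:M'\to\R$ that is positive on $\pr(V\setminus\{w\})$. Let $S\subset M'$ be the monoid generated by $\pr(V\setminus\{w\})$.

Let $\mcA_0$ be the complete local ring of formal series in the monomials $y^as^b$ with $a\in S$ and $b\geq0$. Let $\mcA$ be obtained from it by inverting the $y^a$. By Hensel's lemma, the equation $1+x+g(x,y)=s$ has a unique solution $x\in\mcA_0$ with constant term $-1$. Substituting it gives a homomorphism
$$\iota:\C[M]\to\mcA\qquad\mbox{with}\quad \iota(\sigma)=s .$$
Write $f=\sum_a f_a(x)y^a\neq 0$, and let $a$ minimise $\lambda$ among the exponents with $f_a\neq0$. Then
\begin{equation}\label{lowest}
\iota(f)=f_a(s-1)\,y^a+\mbox{terms with larger }\lambda .
\end{equation}
In particular, $\iota$ is injective. Moreover,
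\begin{equation}\label{support}
\mbox{for } f\in R_m, \mbox{ the exponents of } \iota(f) \mbox{ lie in } (\pr(mP)+S)\times\Z_{\geq0}.
\end{equation}

\begin{lemma}\label{divisible}
If $s^b$ divides $\iota(f)$ in $\mcA$, then $\sigma^b$ divides $f$ in $\C[M]$.
\end{lemma}

\begin{proof}
The ring $\mcA/(s)$ is a domain, so the kernel of $\C[M]\to\mcA/(s)$ is a prime ideal. It meets $\C[M']$ trivially, so it has height at most one. It contains the irreducible element $\sigma$, so it equals $(\sigma)$. Now use induction on $b$.
\end{proof}

\section{{\bf A family of valuations with infinitely many walls}}\label{secFamily}

\subsection{The family $v_\mu^\pm$}

For $\mu\in[0,\infty[$, give $y^as^b$ the \emph{weight} $\lambda(a)+\mu b$. For $f\neq0$, we define three kinds of values in $M'\oplus\Z$:
\begin{itemize}
\item For $0\leq\mu<\infty$, let $v_\mu^+(f)$ be the exponent with the smallest $b$ among the terms of least weight in $\iota(f)$.
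\item For $0<\mu<\infty$, there are finitely many terms of least weight. Let $\ini_\mu(f)$ be their sum, and let $v_\mu^-(f)$ be the exponent with the largest $b$ among them.
\item Let $v_\infty^-(f)$ be the exponent of $\iota(f)$ that minimises first $b$ and then $\lambda(a)$.
\end{itemize}
These are valuations. We write $\Gamma_\mu^\pm\subset\Lambda:=\Z\oplus M'\oplus\Z$ for their value semigroups. All of them contain the element
$$\gamma:=(1,0,1),$$
which comes from $\sigma\in R_1$. For fixed $f$, we have $v_\nu^\pm(f)=v_\mu^+(f)$ if $\nu$ is slightly larger than $\mu$, and $v_\nu^\pm(f)=v_\mu^-(f)$ if $\nu$ is slightly smaller than $\mu$. For $\mu=\infty$, the latter means that $\nu$ is large.

\begin{lemma}\label{stable}
\begin{enumerate}
\item If $\Gamma_\mu^+$ is finitely generated, then $\Gamma_\nu^\pm=\Gamma_\mu^+$ for all $\nu$ slightly larger than $\mu$.
\item Let $0<\mu\leq\infty$. If $\Gamma_\nu^\pm=\Gamma$ for all $\nu$ slightly smaller than $\mu$, then $\Gamma_\mu^-=\Gamma$.
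\end{enumerate}
\end{lemma}

\begin{proof}
For (1), choose finitely many sections whose values generate $\Gamma_\mu^+$. They keep their values for $\nu$ slightly larger than $\mu$, so $\Gamma_\mu^+\subseteq\Gamma_\nu^\pm$. For (2), each section keeps its value $v_\mu^-$ for $\nu$ slightly smaller than $\mu$, so $\Gamma_\mu^-\subseteq\Gamma$. In both cases, \eqref{count} gives equality.
\end{proof}

\begin{definition}
A subset of $\Lambda$ is \emph{admissible} if it is the set of lattice points of a convex cone $T(\mcC(P))$, where $T$ is a shear with $T(1,0)=\gamma$.
\end{definition}

By Lemma \ref{shearLemma}, such a cone is the cone over $\gamma+P'$ for an anticanonical polytope $P'$. By Gordan's lemma, an admissible set is a finitely generated semigroup.

\subsection{Intuition on the family}

Consider the subtorus of rank $n-1$ that fixes $x$. Its reduced spaces are spheres with coordinate $x$, and the toric momentum map is a height function on them with poles $x=0$ and $x=\infty$. The height function $\Re(x)/(1+|x|^2)$ has instead a pole at $x=-1$. By \eqref{lowest}, the valuation $v_0^+$ measures the order of vanishing at this new pole. It is thus the counterpart of the tilted height function in \cite{DH}.

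When $\mu$ increases, the remaining monomials of $\sigma$ become visible. At a wall, the initial forms define a variety with an action of a torus of rank $n-1$. Its reduced spaces are again spheres, and $v_\mu^-$ and $v_\mu^+$ measure the order of vanishing at two different points of them. This picture serves as motivation only and is not used in the proofs.

\subsection{The first tilt}

\begin{proposition}\label{start}
$\Gamma_0^+$ is admissible.
\end{proposition}

\begin{proof}
Write points of $M_\R$ as $a+jw$. The cone $\mcC(P)$ is given by linear conditions on $(m,a)$ together with
$$\alpha(m,a)\leq j\leq\beta(m,a),$$
where $\alpha$ is convex and $\beta$ is concave. Since $w$ is a lattice point of $P$, the inequality $\langle v_i,w\rangle<0$ forces $\langle v_i,w\rangle=-1$. Therefore
$$\beta(m,a)=\min\{m+\langle v_i,a\rangle \mid \langle v_i,w\rangle=-1\}$$
is a minimum of integral linear functions. So $T(m,a,j):=(m,a,\beta(m,a)-j)$ is a shear, and $T(1,0,0)=\gamma$. It replaces the bounds on $j$ by $0\leq b\leq\beta-\alpha$, so $T(\mcC(P))$ is convex.

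Fix $(m,a)$. The coefficients $f_a$ occurring in \eqref{lowest} for $f\in R_m$ are the nonzero combinations of the $x^j$ with $a+jw\in mP$. If there are $k$ such integers $j$, they are consecutive, so the possible orders of vanishing at $x=-1$ are $0,\dots,k-1$. These are the numbers $\beta(m,a)-j$.
\end{proof}

\subsection{Main result}

\begin{theorem}\label{mainTheorem}
There are real numbers $0=\mu_0<\mu_1<\mu_2<\dots$ and anticanonical polytopes $P_0,P_1,P_2,\dots$ with the following properties.
\begin{enumerate}
\item For $\mu\in\ ]\mu_k,\mu_{k+1}[$, the semigroup $\Gamma_\mu^\pm$ is the set of lattice points of the cone over $\gamma+P_k$.
\item Each $P_k$ is equivalent to only finitely many of the others.
\end{enumerate}
\end{theorem}

The next two sections prepare the proof, which is given in Section \ref{secProofs}.

\section{{\bf The behaviour of $\Gamma_\mu^\pm$ at a wall}}\label{secWall}

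\begin{proposition}\label{wall}
Let $0<\mu<\infty$ and let $\Gamma_\mu^-$ be admissible. Then $\Gamma_\mu^+$ is admissible. Moreover, there is a degree preserving bijection $\Gamma_\mu^-\to\Gamma_\mu^+$ that strictly decreases the coordinate $b$ of every point that it moves.
\end{proposition}

If the weight is injective on $M'\oplus\Z$, then $\Gamma_\mu^+=\Gamma_\mu^-$ and there is nothing to prove. Otherwise, since $\lambda$ is injective, its kernel is generated by a single primitive vector $(a_0,b_0)$ with $b_0>0$. Put $\tau:=y^{a_0}s^{b_0}$, and let $z$ be a variable of degree one. Complete $\tau$ to a basis $\eta_1,\dots,\eta_n,\tau$ of the monomials in $z,y,s$. We write $(c,j)\in\Lambda$ for the exponent of $\eta^c\tau^j$. The degree and the weight depend only on $c$, and together they determine $c$.

The elements $z^m\ini_\mu(f)$ with $f\in R_m$ span a $\Z^n$-graded ring
$$Y=\bigoplus_{c\in\Z^n}Y_c\,\eta^c\ \subset\ \C[\Lambda],\qquad Y_c\subset\C[\tau^{\pm1}].$$
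Each $Y_c$ is finite dimensional, and each nonzero element of $Y_c\eta^c$ is itself an initial form. Hence
\begin{equation}\label{twoSides}
\Gamma_\mu^-=\{(c,\deg_\tau q)\mid 0\neq q\in Y_c\},\qquad
\Gamma_\mu^+=\{(c,\ord_0 q)\mid 0\neq q\in Y_c\}.
\end{equation}
The ring $Y$ contains $z$ and $zs$, and it contains $z^my^a$ for any given $a$ and large $m$. So every element $q(\tau)\eta^c$ is a quotient of homogeneous elements of $Y$, and $Y$ has the same fraction field as $\C[\Lambda]$.

\begin{lemma}\label{normal}
$Y$ is finitely generated and normal.
\end{lemma}

\begin{proof}
Call $(c,\deg_\tau q)$ the top exponent of $q\eta^c$. Choose finitely many homogeneous elements whose top exponents generate $\Gamma_\mu^-$. By induction on $\deg_\tau$ within each $Y_c$, they generate $Y$.

The normalisation $Y'$ is a graded subring of $\C[\Lambda]$, and $hY'\subseteq Y$ for some homogeneous $0\neq h\in Y$. For homogeneous $0\neq u\in Y'$, we have $hu^k\in Y$ for all $k$. Letting $k\to\infty$ shows that the top exponent of $u$ lies in the cone spanned by $\Gamma_\mu^-$. By admissibility, it lies in $\Gamma_\mu^-$. Thus $Y'_c$ and $Y_c$ have the same top exponents, so they are equal.
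\end{proof}

The next lemma is the place where we use that $\sigma$ is an anticanonical section. Let $y_1,\dots,y_{n-1}$ be the characters of a basis of $M'$, and abbreviate $\dlog y:=\dlog y_1\wedge\dots\wedge\dlog y_{n-1}$. Set
$$\Omega:=\dlog z\wedge\dlog y\wedge\dlog s=\pm\dlog\eta_1\wedge\dots\wedge\dlog\eta_n\wedge\dlog\tau,$$
and define a bracket by $dh_0\wedge\dots\wedge dh_n=\{h_0,\dots,h_n\}\,\Omega$.

\begin{lemma}\label{bracket}
If $h_0,\dots,h_n\in Y$, then $\{h_0,\dots,h_n\}\in Y$.
\end{lemma}

\begin{proof}
By multilinearity, we may assume that $h_i=z^{m_i}\ini_\mu(f_i)$ with $f_i\in R_{m_i}$. Put $G_i:=z^{m_i}f_i$ and $m:=\sum m_i$, and define $J$ by
$$dG_0\wedge\dots\wedge dG_n=z^mJ\ \dlog z\wedge\dlog y\wedge\dlog x .$$
We claim that $J\in R_{m-1}$. It suffices to check this for $f_i=\chi^{u_i}$. Then $J$ is a multiple of $\chi^{\sum u_i}$, and it vanishes unless the $n+1$ vectors $(m_i,u_i)$ are linearly independent. In that case their sum is interior to $\mcC(P)$, and the claim follows from \eqref{interior}. Consequently $\sigma J\in R_m$.

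Since $\iota(\sigma)=s$, the chain rule gives
$$z^m\iota(\sigma J)=\iota(x\,\partial_x\sigma)\cdot\{\iota G_0,\dots,\iota G_n\}.$$
The series $\iota(x\,\partial_x\sigma)=\iota(x+x\,\partial_xg)$ equals $-1$ plus terms of positive weight. The bracket is a determinant of the derivations $z\partial_z$, $y_k\partial_{y_k}$ and $s\partial_s$, which preserve weights. Hence $\{h_0,\dots,h_n\}$ is either zero or equal to $-z^m\ini_\mu(\sigma J)$.
\end{proof}

We now describe $Y$ by its divisors, as is customary for torus actions of complexity one (cf.\ Altmann $\&$ Hausen \cite{AH}). Let $D$ be a homogeneous prime ideal of height one. The valuation $\ord_D$ restricts to a valuation of $\C(\tau)$, so
$$\ord_D(q\eta^c)=e_D\ord_{p_D}(q)+\varphi_D(c).$$
Here $e_D\in\Z_{\geq0}$, $p_D\in\CP^1$, and $\varphi_D$ is an integral linear function. If $e_D>0$, we say that $D$ \emph{lies over} $p_D$.

\begin{lemma}\label{reduced}
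If $D$ lies over $p\in\C^*$, then $e_D=1$.
\end{lemma}

\begin{proof}
By Lemma \ref{normal}, $\operatorname{Spec}Y$ is smooth at the generic point of $D$. Choose $h_0,\dots,h_n\in Y$ whose differentials form a basis there. Lemma \ref{bracket} gives
$$\ord_D\Omega=-\ord_D\{h_0,\dots,h_n\}\leq0 .$$
On the other hand,
$$\Omega=\pm\frac{\tau-p}{\tau}\ \dlog\eta_1\wedge\dots\wedge\dlog\eta_n\wedge\dlog(\tau-p),$$
and a wedge product of logarithmic differentials has at most a simple pole along $D$. Hence $\ord_D\Omega\geq e_D-1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{wall}]
Since $Y$ is normal, $q\eta^c$ lies in $Y$ if and only if $\ord_D(q\eta^c)\geq0$ for all homogeneous primes $D$ of height one. The other primes of height one contain no nonzero homogeneous element and impose no condition. Only finitely many $D$ have $\varphi_D\neq0$, and only finitely many lie over $0$ or $\infty$. At least one lies over each of these two points, because the $Y_c$ are finite dimensional. Define
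\begin{align*}
H&:=\{c\in\R^n\mid\varphi_D(c)\geq0\mbox{ for all } D \mbox{ with }e_D=0\},\\
\alpha(c)&:=\max_{D\text{ over }0}\bigl(-\varphi_D(c)/e_D\bigr),\qquad
\beta(c):=\min_{D\text{ over }\infty}\varphi_D(c)/e_D,\\
\kappa_p(c)&:=\max\bigl(\{0\}\cup\{-\varphi_D(c)\mid D\mbox{ over }p\}\bigr)\quad\mbox{for }p\in\C^*.
\end{align*}
Almost all $\kappa_p$ vanish. Their sum $\kappa\geq0$ is a maximum of finitely many integral linear functions.

We have $Y_c=0$ for $c\notin H$. For $c\in H$, Lemma \ref{reduced} shows that $Y_c$ consists of the Laurent polynomials $q$ with $\ord_0q\geq\alpha(c)$, with $\deg_\tau q\leq\beta(c)$, and with $\ord_pq\geq\kappa_p(c)$ for all $p\in\C^*$. Thus
$$Y_c=\prod_{p\in\C^*}(\tau-p)^{\kappa_p(c)}\cdot\operatorname{span}\{\tau^j\mid\alpha(c)\leq j\leq\beta(c)-\kappa(c)\}.$$
By \eqref{twoSides}, $\Gamma_\mu^-$ and $\Gamma_\mu^+$ are the sets of lattice points of
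$$\mcC^-=\{c\in H,\ \alpha+\kappa\leq j\leq\beta\}\quad\mbox{and}\quad\mcC^+=\{c\in H,\ \alpha\leq j\leq\beta-\kappa\}.$$
Both are convex rational polyhedral cones, so they are determined by their lattice points. The shear $(c,j)\mapsto(c,j-\kappa(c))$ maps $\mcC^-$ onto $\mcC^+$. The element $zs\in Y$ is a monomial and has no zeros in $\C^*$, so $\kappa$ vanishes at its $c$-coordinate and the shear fixes $\gamma$. Hence $\Gamma_\mu^+$ is admissible. Finally, the shear decreases $b$ by $\kappa(c)b_0$.
\end{proof}

\section{{\bf The far end of the family and the size of the polytopes}}\label{secNumber}

The choice of $V$ in Lemma \ref{jam} was made for the following reason.

\begin{proposition}\label{noEnd}
$\Gamma_\infty^-$ is not admissible.
\end{proposition}

\begin{proof}
Assume that it is. Then $\gamma=(1,0,1)$ is interior to its cone, so $\Gamma_\infty^-$ contains a point $(m,a,b)$ with $b>m$. By Lemma \ref{divisible}, some $0\neq f\in R_m$ has the form $f=\sigma^bf'$ with $f'\in\C[M]$.

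Let $e$ be an exponent of $f'$. Newton polytopes add under multiplication, so $bp+e\in mP$ for all $p\in V$. If the facet $F_i$ contains some $p\in V$, then $-b+\langle v_i,e\rangle\geq-m$. Thus $\langle v_i,e\rangle>0$ for all facets that meet $V$, which contradicts Lemma \ref{jam}.
\end{proof}

The second observation will turn distinct polytopes into inequivalent ones.

\begin{lemma}\label{finite}
Let $B\subset\R^n$ be bounded and let $K\subset\R^n$ be a pointed closed convex cone. Then $B+K$ contains only finitely many polytopes equivalent to a given anticanonical polytope $P'$.
\end{lemma}

\begin{proof}
Choose $\varepsilon>0$ with $-\varepsilon P'\subseteq P'$. If $A\in\GL_n(\Z)$ and $AP'\subseteq B+K$, then
$$AP'\subseteq(B+K)\cap\bigl(-\varepsilon^{-1}(B+K)\bigr).$$
The right hand side is bounded because $K$ is pointed. Since $P'$ contains a ball around $0$, there are only finitely many such $A$.
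\end{proof}

\section{{\bf The tori and their holomorphic discs}}\label{secTori}

The following statement is a form of the result of Galkin $\&$ Mikhalkin \cite{GM}. Its proof follows the degeneration argument of \cite{NNU,GM}.

\begin{proposition}\label{tori}
Let $P'$ be an anticanonical polytope with facet normals $v_i$. For sufficiently divisible $r$, let $X_0=X_{P'}\subset\CP^d$ be embedded by the lattice points of $rP'$. Let $(X_t)$ be a flat family of subschemes of $\CP^d$ over a disc such that $X_t$ is smooth with $\mathcal O(1)\simeq K_{X_t}^{-r}$ for $t\neq0$. Then, for small $t>0$, there are a monotone torus $L_t\subset X_t$ and an identification $H_1(L_t;\Z)=N$ such that $n_{L_t}(v_i)=1$ for all $i$.
\end{proposition}

\begin{proof}
We use the Fubini--Study form for which a line has area $1/r$. It represents $c_1(X_t)$ for $t\neq0$, and the momentum polytope of $X_0$ is $P'$. Let $L_0\subset X_0$ be the fibre over $0$. For $u\in N$, put
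$$\phi(u):=-\min_{\xi\in P'}\langle u,\xi\rangle.$$

\emph{Step 1: Discs in $X_0$.} Let $f=[f_a]_{a\in rP'\cap M}$ be a holomorphic disc in $X_0$ with boundary on $L_0$, where the $f_a$ have no common zero. It leaves the open torus of $X_0$ at finitely many points $\zeta$. At each of them, the orders of vanishing of the characters define a vector $0\neq u_\zeta\in N$, and
$$\ord_\zeta f_a=\langle u_\zeta,a\rangle+r\phi(u_\zeta).$$
On the boundary, the numbers $\rho_a:=|f_a|^2/\sum_{a'}|f_{a'}|^2$ are constant, with $\sum\rho_a=1$ and $\sum\rho_aa=0$. A disc with boundary on this torus orbit of $\CP^d$ has area $\frac1r\sum_a\rho_a\sum_\zeta\ord_\zeta f_a$. Together with the argument principle, this gives
\begin{equation}\label{area}
\operatorname{area}(f)=\sum_\zeta\phi(u_\zeta),\qquad[\partial f]=\sum_\zeta u_\zeta .
\end{equation}

Suppose that there is just one such point, say $\zeta=0$, and that $u_0=v_i$. By the maximum principle, $\chi^u\circ f$ is a constant times $\zeta^{\langle v_i,u\rangle}$ for each $u\in M$. As $v_i$ is primitive, the facet $F_i$ gives a smooth chart $\C\times(\C^*)^{n-1}$ of $X_0$. In this chart, $L_0$ is a product of circles and $f$ is the standard disc in the first factor. It has area one and Maslov index two. Exactly one such disc passes through each point of $L_0$, and it is regular for the problem with this point constraint. We call these the \emph{basic discs} of $F_i$.

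\emph{Step 2: The torus $L_t$.} The family is smooth along the smooth locus of $X_0$. For small $t>0$, symplectic parallel transport therefore embeds a neighbourhood of $L_0$ and of all basic discs into $X_t$. Let $L_t$ be the image of $L_0$.

The difference between the area and half the Maslov index vanishes on spheres in $X_t$, so it depends only on the boundary class of a disc. It vanishes on the transported basic discs, whose boundary classes $v_i$ span $N_\R$. Hence $L_t$ is monotone.

\emph{Step 3: Discs in $X_t$.} Fix $i$ and points $p_t\in L_t$ that converge to $p_0\in L_0$. Consider a sequence of holomorphic discs in $X_t$, with $t\to0$, of Maslov index two and boundary class $v_i$, whose boundaries pass through $p_t$. They have area one. The isotropic submanifolds $L_t\subset\CP^d$ converge smoothly to $L_0$, and by the isotropic neighbourhood theorem they extend to smoothly converging germs of Lagrangian submanifolds of $\CP^d$. So Gromov compactness applies in $\CP^d$, and a subsequence converges to a stable disc in $X_0$ with boundary on $L_0$.

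Let $u_1,\dots,u_k$ be the vectors $u_\zeta$ of all its disc components. By \eqref{area},
$$\sum_ju_j=v_i\quad\mbox{and}\quad\sum_j\phi(u_j)\leq1 .$$
For $\xi\in F_i$, we get $-1=\sum_j\langle u_j,\xi\rangle\geq-\sum_j\phi(u_j)\geq-1$. So equality holds term by term, and each $u_j$ is constant and negative on $F_i$. Thus $u_j$ is a positive multiple of $v_i$. Since $v_i$ is primitive, $k=1$.

The limit therefore contains a basic disc. This disc uses up all the area, so no bubbling occurs and the convergence is smooth. The basic disc through $p_0$ is regular and lies in the smooth locus. By the implicit function theorem, for small $t$ there is exactly one disc in $X_t$ of the required kind, and it is regular. Hence $n_{L_t}(v_i)=1$.
\end{proof}

\section{{\bf The proofs of Theorem \ref{mainTheorem} and of the results in the introduction}}\label{secProofs}

\begin{proof}[Proof of Theorem \ref{mainTheorem}]
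By Proposition \ref{start}, $\Gamma_0:=\Gamma_0^+$ is admissible. Suppose that $\mu_k$ has been found and that $\Gamma_k:=\Gamma_{\mu_k}^+$ is admissible. Let $]\mu_k,\mu_{k+1}[$ be the largest interval with left end $\mu_k$ on which $\Gamma_\mu^\pm=\Gamma_k$. By Lemma \ref{stable}, this interval is nonempty and $\Gamma_{\mu_{k+1}}^-=\Gamma_k$.

Proposition \ref{noEnd} shows that $\mu_{k+1}<\infty$, and Proposition \ref{wall} shows that $\Gamma_{k+1}:=\Gamma_{\mu_{k+1}}^+$ is admissible. Moreover $\Gamma_{k+1}\neq\Gamma_k$, since otherwise Lemma \ref{stable}\,(1) would enlarge the interval. By Lemma \ref{shearLemma}, each $\Gamma_k$ is the set of lattice points of the cone over $\gamma+P_k$ for an anticanonical polytope $P_k$. This proves (1).

Let $\Sigma_k(m)$ be the sum of the coordinates $b$ of the points of degree $m$ in $\Gamma_k$. By Proposition \ref{wall}, $\Sigma_{k+1}(m)\leq\Sigma_k(m)$ for all $m$, with strict inequality for some $m$. Hence the $P_k$ are pairwise distinct.

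Let $K$ be the cone spanned by $S\times\{0\}$ and $(0,1)$. It is pointed, because $\lambda(a)+b$ is positive on its nonzero generators. By \eqref{support}, all $P_k$ lie in $(\pr(P)\times\{-1\})+K$. Now Lemma \ref{finite} gives (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{introDeg}]
By Theorem \ref{mainTheorem}\,(1) and Proposition \ref{anderson}, $X_P$ degenerates to each $X_{P_k}$. By Theorem \ref{mainTheorem}\,(2), the $P_k$ represent infinitely many equivalence classes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{introTori}]
Let $X_P$ be the toric fibre. After removing finitely many points from the base curve, we may assume that all other fibres are Fano manifolds. By Moser's argument, they are all symplectomorphic to $(X,\omega)$. All fibres are Gorenstein, so the relative anticanonical sheaf is a relatively ample line bundle.

Fix $k$ and a sufficiently divisible $r$. Near the toric fibre, the $r$-th power of this bundle embeds the family in $\CP^d$, and the embedding restricts on $X_P$ to the one given by $R_r$. Let $\mathcal H$ be the set of points of the Hilbert scheme that are projectively equivalent to one of the embedded smooth fibres. It is constructible and $\mathrm{PGL}_{d+1}$-invariant, and its closure contains $X_P$. By Proposition \ref{anderson}, its closure also contains $X_{P_k}$.

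Choose a holomorphic disc in the Hilbert scheme that is centred at $X_{P_k}$ and otherwise lies in $\mathcal H$. Proposition \ref{tori} applies to the resulting family. It gives a monotone torus $L_k\subset(X,\omega)$ such that $n_{L_k}(v)=1$ for all facet normals $v$ of $P_k$.

Suppose that infinitely many $L_k$ are equivalent to one torus $L$. The set $E:=\{u\neq 0\mid n_L(u)\neq0\}$ is finite by Section \ref{subCount}. For each of these $k$, a lattice isomorphism maps the facet normals of $P_k$ into $E$. An anticanonical polytope is determined by its facet normals, so these $P_k$ fall into finitely many equivalence classes. This contradicts Theorem \ref{mainTheorem}\,(2). Hence the $L_k$ represent infinitely many equivalence classes of tori.
\end{proof}

\begin{proof}[Proof of Corollary \ref{introCor}]
(1) By Delzant's theorem \cite{De}, a closed monotone symplectic toric manifold is, up to scaling, a smooth $X_P$ with $P$ reflexive and $[\omega]=c_1$. Apply Theorem \ref{introTori} to the constant family.

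(2) Projective space is covered by (1). A smooth hypersurface of degree $2\leq\delta\leq n+1$ in $\CP^{n+1}$ lies in a pencil with the hypersurface $\{x_0^\delta=x_1\cdots x_\delta\}$. The latter is an irreducible binomial hypersurface that is smooth in codimension one, so it is normal and toric. By adjunction, it is Gorenstein and Fano.

(3) Partial flag manifolds degenerate to Gorenstein toric Fano varieties, see Batyrev $\&$ Ciocan-Fontanine $\&$ Kim $\&$ van Straten \cite{BCKS}.
\end{proof}

\end{document}
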